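\documentclass[aps,prl,onecolumn]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{A variational proof of exponentially narrow homoclinic snaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that localised patterns in the cubic-quintic Swift--Hohenberg equation snake at every sufficiently small amplitude, and we establish the asymptotic width of the snaking region. This width has so far been accessible only through formal asymptotics or uncontrolled approximations. The proof uses a trial function accurate enough that the variational error is exponentially smaller than the pinning effect. The prefactor of the width is obtained as a convergent integral of positive terms, so no computation is needed to show that it is nonzero.
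\end{abstract}

\maketitle

A front between a uniform state and a periodic pattern can lock to the pattern and remain at rest over an interval of parameter values \cite{pome86,bens88}. Pairs of such fronts form localised states, whose branches snake back and forth across this interval \cite{wood99,burk07}. The many physical settings in which this happens are reviewed in \cite{bram24}.

When the pattern is weak the interval is exponentially narrow. Kozyreff and Chapman \cite{kozy06,chap09} calculated its width by formal exponential asymptotics. Dean, Matthews, Cox and King \cite{dean11} did so for the cubic-quintic Swift--Hohenberg equation, finding the prefactor by numerical iteration, and the method has since been extended to general reaction-diffusion systems \cite{vill25}. Susanto and Matthews \cite{susa11,matt11} obtained the same scaling by inserting the weakly nonlinear front into the Lagrangian. None of these calculations bounds its error.

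The rigorous theory has not covered this limit. Beck et al.\ \cite{beck09} deduced snaking from hypotheses on a family of fronts, and van den Berg, Duchesne and Lessard \cite{berg25} verified such hypotheses with computer assistance in non-perturbative examples. At small amplitude one must control an exponentially small splitting and also show that its prefactor, a Stokes constant, does not vanish. In related problems the latter step has been done numerically \cite{gaiv11} or by computer-assisted proof \cite{bald22}.

Here we carry out both steps analytically, giving what is to our knowledge the first proof of the exponential law for the snaking width. The starting point is the variational idea of \cite{susa11}. We replace its trial function by the exact solution of a modified equation from which the resonance responsible for pinning has been removed. The residual is $\OO(e^{-4/\ep})$, where $\ep$ is the small parameter. This is larger than the pinning effect, of order $e^{-2\pi/\ep}$, but only its square enters the variational error. We also borrow several established tools: matching at a complex singularity \cite{gelf99}, an integral equation in wavenumber space \cite{yang97}, positivity of a Borel transform \cite{gelf01}, and a far-field/core decomposition \cite{lloy17}.

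We consider steady solutions of
\begin{equation}
\partial_tu=ru-(1+\partial_x^2)^2u+b_3u^3-b_5u^5,\qquad b_3,b_5>0,
\label{gov}
\end{equation}
and define
\begin{equation}
\ep=\sqrt{\frac{27b_3^2}{160b_5}},\qquad A_M=3\sqrt{\frac{b_3}{10b_5}},\qquad
\delta r_m=\frac{2\pi\Lambda}{5\ep}\,e^{-2\pi/\ep},
\label{drm}
\end{equation}
where $\Lambda>37$ is the absolute constant given by (\ref{Lam}) below. We shall prove the following. For every sufficiently small $\ep$, (\ref{gov}) has a branch of even and a branch of odd localised states, parametrised by $L\in[32/\ep^2,\infty)$, on which
\begin{equation}
u=A_M\left[\frac{\cos(kx+\phi)}{\sqrt{1+e^{\ep(k|x|-L)}}}+\OO(\ep)\right],\qquad
r=r_0\mp\delta r_m\left[\cos 2L+o(1)\right].
\label{main}
\end{equation}
The upper sign and $\phi=0$ refer to the even states, and the lower sign and $\phi=\pi/2$ to the odd states. Here $k=1+\OO(\ep^2)$, and $r_0=-\ep^2+\OO(\ep^4)$ depends only on $\ep$. The $o(1)$ term and its first two $L$-derivatives tend to zero as $\ep\to0$, uniformly in $L$. Each branch therefore has infinitely many folds, all nondegenerate, spaced by $\pi/2+o(1)$ in $L$. There is also a closed loop of stationary fronts, which fills an $r$-interval of width $2\delta r_m[1+o(1)]$, and the folds converge to the ends of this interval as $L\to\infty$.

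Setting $u=A_Mv/2$ and $r=-\ep^2\mu$ turns the steady problem into
\begin{equation}
\ep^{-2}(1+\partial_x^2)^2v+f(v)=0,\qquad f(v)=\mu v-\tfrac43v^3+\tfrac3{10}v^5 .
\label{sc}
\end{equation}
We introduce $X=\ep kx$ and $\theta=kx+\varphi$, write $1/k=\omega=1-\ep q$, and put $D=\partial_\theta+\ep\partial_X$, so that $\partial_x=kD$. The trial function has the form $V=\sum_{n\ \rm odd}V_n(X)e^{in\theta}$, with residual and Lagrangian density
\begin{equation}
E=\ep^{-2}(1+k^2D^2)^2V+f(V),\qquad
\mathcal G=\frac{[(1+k^2D^2)V]^2}{2\ep^2}+\frac\mu2V^2-\frac{V^4}3+\frac{V^6}{20}.
\label{EG}
\end{equation}
A subscript $n$ denotes a Fourier coefficient in $\theta$, and a prime denotes $\partial_X$. At leading order $\mu=1$, $q=0$ and $V=2R\cos\theta$, where
\[
R=(1+e^{-X})^{-1/2},\qquad 4R''=R-4R^3+3R^5 .
\]

On the $n$th harmonic the linear part of $E$ has symbol $\ep^{-2}k^4[(n+p)^2-\omega^2]^2$, where $p$ stands for $-i\ep\partial_X$. Its zeros near $p=\pm2$ cause the pinning. To remove them, fix an odd function $\tau\in C_c^\infty(\mathbb R)$ with $\tau(p)=p$ for $|p|\le7/4$ and $|\tau|\le15/8$, and let
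\[
\tau_\ep(p)=\frac1{\ep\sqrt\pi}\int\tau(s)e^{-(p-s)^2/\ep^2}ds .
\]
This function is odd and entire. Substituting $s=\re p-\ep t$ shows that on the lines $\im p=\text{const}\in[-\ep,\ep]$ it is bounded in the Schwartz class and equals $\tau(\re p)+\OO(\ep)$. It also shows that $\tau_\ep(p)-p=\OO(e^{-1/(20\ep^2)})$ on these lines when $|\re p|\le3/2$. We define $V$, $\mu$ and $q$ by
\begin{equation}
4(\partial_X\pm iq)^2V_{\pm1}=m_{\pm1}f(V)_{\pm1},\qquad V_n=-\ep^2m_nf(V)_n\quad(|n|\ge3),
\label{mod}
\end{equation}
with the Fourier multipliers
\[
m_{\pm1}(p)=\frac{4\omega^4}{[1+\omega\pm\tau_\ep(p)]^2},\qquad
m_n(p)=\frac{\omega^4}{\{[n+\tau_\ep(p)]^2-\omega^2\}^2}.
\]
If $\tau_\ep(p)$ were replaced by $p$, (\ref{mod}) would be the equation $E=0$.

We solve (\ref{mod}) in the strip $|\im X|<\pi-\lambda\ep$, where $\lambda\ge1$ and $\lambda\ep\le1/20$. Until $\lambda$ is fixed, constants are independent of both $\lambda$ and $\ep$. Let $\rho=\min(1,|X-i\pi|,|X+i\pi|)$. For an analytic function $h$ with limit $h^\infty$ as $\re X\to+\infty$, set
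\[
\|h\|_\sigma=|h^\infty|+\sup\rho^\sigma e^{|\re X|/4}\left|h-h^\infty\mathbf 1_{\re X>0}\right|,
\]
and for functions of $(X,\theta)$ use $\sum_ne^{|n|}\|h_n\|_\sigma$. Then $\|h\tilde h\|_{\sigma+\tilde\sigma}\le\|h\|_\sigma\|\tilde h\|_{\tilde\sigma}$ and $\|h\|_\sigma\le(\lambda\ep)^{-\delta}\|h\|_{\sigma+\delta}$ for $\delta\ge0$.

The properties of $\tau_\ep$ give
\[
m_nh=m_n(0)h+\int K_n(s)h(X-\ep s)\,ds,\qquad \int K_n\,ds=0,\qquad
|K_n(s)|\le\frac{C_Ne^{-\ep|s|}}{n^4(1+|s|)^N}
\]
for every $N$, and $\partial_\omega K_n$ obeys the same bound. Write $m_{\pm1}=m_e\pm im_o$. The operators $m_e$ and $m_o$ have real kernels, even and odd respectively, with $m_e(0)=1+\OO(\ep q)$ and $m_o(0)=0$. Since $\rho(X)\le(1+|s|)\rho(X-\ep s)$, Taylor's formula yields
\begin{equation}
\|m_nh\|_\sigma\le Cn^{-4}\|h\|_\sigma,\qquad
\|[m_{\pm1}-m_{\pm1}(0)]h\|_\sigma\le C\ep\|h'\|_\sigma,\qquad
\|[m_e-m_e(0)]h\|_\sigma\le C\ep^2\|h''\|_\sigma .
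\label{mult}
\end{equation}

Linearising about $R$ produces the operators $\mathcal M_\pm=-4\partial_X^2+Q_\pm$, where $Q_+=1-12R^2+15R^4$ and $Q_-=1-4R^2+3R^4$. They satisfy $\mathcal M_+R'=\mathcal M_-R=0$. The equations $\mathcal M_+a+\delta R=h$ and $\mathcal M_-c-8qR'=h$, the latter with $h^\infty=0$, are solved by
\begin{equation}
\begin{aligned}
\delta&=2\int_{\mathbb R}hR',& a&=-\frac{R'}4\int_0^X\frac{ds}{R'(s)^2}\int_{-\infty}^sR'(h-\delta R),\\
q&=-\frac14\int_{\mathbb R}hR,& c&=\frac R4\int_X^\infty\frac{ds}{R(s)^2}\int_{-\infty}^sR(h+8qR').
\end{aligned}
\label{green}
\end{equation}
Both inner integrals vanish at $s=\infty$. Also $R,R'\asymp e^{X/2}$ as $X\to-\infty$, while $1-R,R'\asymp e^{-X}$ as $X\to+\infty$. Hence on the real axis (\ref{green}) preserves convergence at both ends at any exponential rate in $(0,1/2)$, with $a^\infty=(h^\infty-\delta)/4$ and $c^\infty=0$. In the strip we have
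\begin{equation}
|\delta|+\|a\|_\sigma+\|a'\|_{\sigma+1}\le C\|h\|_{\sigma+2}\quad(\sigma>\tfrac32),\qquad
|q|+\|c\|_\sigma+\|c'\|_{\sigma+1}\le C\|h\|_{\sigma+2}\quad(\sigma>\tfrac12).
\label{lin}
\end{equation}
To see this, continue the solutions from the real axis along vertical segments. For $|\re X|\ge1$, Gronwall's inequality applies to the difference between the solution and its limit. For $|\re X|\le1$ and $\im X\geq0$, use the homogeneous solutions $y_1$ and $y_1\int_{i\pi}^Xy_1^{-2}$, with $y_1=R'$ or $R$. Their sizes are $\rho^{-\beta}$ and $\rho^{\beta+1}$, with $\beta=3/2$ or $1/2$ respectively. At a point $s$ of the segment $\rho(s)\asymp\rho(X)+|X-s|$, so variation of constants gives a term bounded by
\[
C\|h\|_{\sigma+2}\,\rho(X)^{-\beta}\int\rho(s)^{\beta-\sigma-1}|ds|\le C\|h\|_{\sigma+2}\,\rho(X)^{-\sigma}.
\]
Differentiating costs one power of $\rho(X)$, and the lower half of the strip is treated in the same way.

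Now put $V_{\pm1}=R+a\pm ic$, and let $H$ be the sum of the harmonics with $|n|\ge3$. We require $a$, $c$ and $H$ to be real for real arguments, with $c^\infty=0$ and $H^\infty$ even in $\theta$. Then $f(V)_{\pm1}=F\pm iG$, where
\[
F=4R''+Q_+a+(\mu-1)R+\tilde F,\qquad G=Q_-c+\tilde G,\qquad G^\infty=0 .
\]
Each term of $\tilde F$ and $\tilde G$ either contains $H$ or is at least quadratic in $(a,c,\mu-1)$. The first equation in (\ref{mod}) becomes
\begin{align}
\mathcal M_+a+(\mu-1)R&=-8qc'-4q^2(R+a)-\tilde F-(m_e-1)F+m_oG,\label{fa}\\
\mathcal M_-c-8qR'&=8qa'-4q^2c-\tilde G-(m_e-1)G-m_oF.\label{fc}
\end{align}
Together with (\ref{green}) and the second equation in (\ref{mod}), these define a fixed point problem that preserves the conditions just imposed.

For the bookkeeping, define the norm of order $\gamma$ to be $\ep^{-\gamma}|h|$ for a number, $\ep^{-\gamma}(\|h\|_{\gamma+1/2}+\|h'\|_{\gamma+3/2})$ for a profile such as $R$, $a$, $c$ or $H$, and $\ep^{-\gamma}\|h\|_{\gamma+5/2}$ for a forcing. Lowering the order by $1/4$ gains a factor $\lambda^{-1/4}$. A product of at most five profiles is a forcing whose order is the sum of their orders, and by (\ref{mult}) the operators $m_o$ and $m_e-m_e(0)$ raise this order by one. On $R''$ the latter operator raises it by two. By (\ref{lin}), solving (\ref{fa}) preserves orders $\gamma>1$, and solving (\ref{fc}) preserves orders $\gamma>0$.

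Take the unit ball in which $(c,q)$, $(a,\mu-1)$ and $H$ have orders $3/4$, $5/4$ and $3/2$. By these rules the right side of (\ref{fc}) has order $1$, that of (\ref{fa}) has order $3/2$, and the new $H$ has order $2$. The same count applies to differences, because the terms are polynomial in the unknowns apart from the multipliers, which depend smoothly on $\ep q$. The map thus has size and Lipschitz constant at most $C\lambda^{-1/4}$. We fix $\lambda$ so large that it is a contraction of the ball, and denote the parameters of the fixed point by $\nu_*=(\mu_*,q_*)$. At the fixed point $(c,q_*)$ has order $1$ and $H$ has order $2$, so the right side of (\ref{fa}) has order $2$. Therefore
\begin{equation}
|q_*|+\|c\|_{3/2}\le C\ep,\qquad
|\mu_*-1|+\|a\|_{5/2}+\sum_{|n|\ge3}n^4e^{|n|}\|V_n\|_{5/2}\le C\ep^2,
\label{size}
\end{equation}
with the corresponding bounds on first derivatives. From now on $V$, $E$ and $\mathcal G$ refer to this solution.

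The residual is exponentially small. By (\ref{mod}), $E_n=d_n(p)V_n$, where $d_n$ is the difference between the true and modified symbols. It is $\ep^{-2}[p-\tau_\ep(p)]$ times a factor of size $\OO((1+|n|+|p|)^3)$. Since $d_n(0)=0$, we can write $E_n=[\ep d_n/(ip)]V_n'$. Analyticity in the strip shows that $\int V_n'e^{-ipX/\ep}dX=\OO(e^{-|n|}e^{-3|\re p|/\ep})$ for $|\im p|\le\ep/8$. Invert the transform along $\im p=\pm\ep/8$. The range $|\re p|\le3/2$ is negligible, and the rest contributes $e^{-9/(2\ep)}$ times a power of $\ep$. Hence, for real arguments,
\begin{equation}
|\partial_X^i\partial_\theta^jE|\le C_{ij}\,e^{-4/\ep}e^{-|X|/8}.
\label{res}
\end{equation}

We next correct the trial function to an exact solution. Define $Y=(A,B)\in\mathbb C^2$ by the invertible change of variables
\begin{equation}
Ae^{i\theta}=\frac v2-\frac i4(v_{xxx}+3v_x),\qquad
Be^{i\theta}=-\frac\omega{4\ep}\left[v_{xxx}+v_x+i(v_{xx}+v)\right].
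\label{AB}
\end{equation}
With $\theta=X/\ep+\varphi$ and $v=2\re(Ae^{i\theta})$, equation (\ref{sc}) is equivalent to
\begin{equation}
\frac{dA}{dX}=-iqA+B+\frac{i\ep\omega}4e^{-i\theta}f(v),\qquad
\frac{dB}{dX}=-iqB+\frac{\omega^2}4e^{-i\theta}f(v).
\label{sys}
\end{equation}
The trial function gives $Y_*(X,\theta)=(R,R')+\OO(\ep)$, which satisfies (\ref{sys}) with $f$ replaced by $f-E$.

Periodic solutions $P(\theta)$ that are cosine series in odd harmonics are the $X$-independent solutions of (\ref{mod}), since $\tau_\ep(0)=0$. At $(\mu,q,\ep)=(1,0,0)$ we have $P=2\cos\theta$, and the linearisation is invertible because $Q_+(\infty)=4$. The implicit function theorem gives a locally unique $P$, analytic in $\nu=(\mu,q)$ and $\ep$, with higher harmonics of size $\OO(\ep^2)$. In particular $V^\infty=P$ at $\nu=\nu_*$. The image $Z(\theta;\nu)$ of $P$ under (\ref{AB}) is also analytic at $\ep=0$, where it equals $(P_1,iqP_1)$. Thus $\ep^{-1}\partial_\theta Z$ is bounded.

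For any $\varphi$ and any $\ell\in[32/\ep,\infty]$, we seek a solution of (\ref{sys}) on $X\le\ell$ of the form
\begin{equation}
Y=Y_*+R\,[Z(\theta;\nu)-Z(\theta;\nu_*)]+y(X),\qquad
\re y_A(0)=0,\qquad e^{\ell/8}\,\Pi[Y-Z(\theta;\nu)]_{X=\ell}=0,
\label{bvp}
\end{equation}
where $\Pi(A,B)=(\im A,B)$. The last condition is omitted if $\ell=\infty$. The unknowns are $\nu$ and $y$, with norm $|\nu-\nu_*|+\sup e^{|X|/8}(|y|+|y'|)$, and the defect in (\ref{sys}) is measured by $\sup e^{|X|/8}|\cdot|$. Because $0$ and $Z$ are exact solutions, this is a smooth problem in these norms, with uniformly bounded second derivative. At $y=0$, $\nu=\nu_*$ its residual is $\OO(e^{-4/\ep})$, by (\ref{res}) and $e^{-\ell/8}\le e^{-4/\ep}$.

We claim that the linearisation there has an inverse bounded uniformly in $\ep$, $\varphi$ and $\ell$. Its differential part is $y'-M(X,\theta)(y,\dot\nu)$, where a dot denotes a variation. The matrices $M$ and $\partial_XM$ are bounded, and their $\dot\nu$-columns are $\OO(e^{-|X|/4})$. Let $\bar M$ be the mean of $M$ over $\theta$, and let $N$ be the solution of $\partial_\theta N=M-\bar M$ with zero mean. The substitution $y\to y+\ep N(y,\dot\nu)$ and its inverse are uniformly bounded, and it replaces $M$ by $\bar M$ up to an operator of norm $\OO(\ep)$. It therefore suffices to treat the averaged problem at $\ep=0$. In terms of $(\dot A,\dot B)=y+R\dot Z$, where $\dot Z=(-\dot\mu/4,i\dot q)$, this is
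\[
\dot A'+i\dot qR-\dot B=h_1,\qquad
\dot B'+i\dot qR'-\tfrac14\left(Q_+\re\dot A+iQ_-\im\dot A+\dot\mu R\right)=h_2 .
\]
For finite $\ell$, first extend $h_1$ and $h_2$ to the whole line with the same weighted bound. Remove $h_1$ by subtracting $(h_3,-h_3)$, where $h_3$ is the decaying solution of $h_3'+h_3=h_1$. The system is then solved by (\ref{green}), and the condition at $X=0$ is met by adding a multiple of $(R',R'')$.

The remaining homogeneous solutions that decay as $X\to-\infty$ are spanned by
\[
i(R,R');\qquad i(\ell-X)(R,R')\ \text{ with }\dot q=1;\qquad (a_\ell,a_\ell')\ \text{ with }\dot\mu=8e^{-\ell}.
\]
Here $a_\ell=e^{-\ell}R'\int_0^X(R/R')^2$, plus the $\OO(e^{-\ell})$ multiple of $R'$ needed for the condition at $X=0$. On the whole line no nontrivial combination of these has $y$ in the weighted space, which settles the case $\ell=\infty$. For finite $\ell$ each has norm $\OO(e^{\ell/8})$, and their values of $\Pi[(\dot A,\dot B)-\dot Z]$ at $X=\ell$ tend to $(1,0)$, $(0,-i)$ and $(0,1)$ as $\ell\to\infty$. A unique combination of bounded norm therefore corrects the last condition in (\ref{bvp}). This proves the claim.

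The inverse function theorem now gives a solution of (\ref{sys}) and (\ref{bvp}) with norm $\OO(e^{-4/\ep})$, unique in a ball of fixed radius. It is $\pi$-periodic in $\varphi$, and each derivative of $\mu$ with respect to $(\varphi,\ell)$ is bounded by a power of $1/\ep$. For the $\ell$-derivatives, fix the domain near a value $\ell_1$ by setting $X=s+(\ell-\ell_1)\chi(s-\ell_1)$, where $\chi$ is smooth, vanishes on $(-\infty,-1]$ and equals one near $0$. All derivatives of the problem are then bounded by powers of $1/\ep$, and implicit differentiation gives the assertion.

The bound $\mu-\mu_*=\OO(e^{-4/\ep})$ is too crude to detect pinning, and this is where the variational structure is used. Regard $V$, $E$ and their partial derivatives as functions of $x$ through $X=\ep k_*x$ and $\theta=k_*x+\varphi$. The exact solution is $v=V+w$, where $w$ and its first three derivatives are $\OO((1+|x|)e^{-4/\ep})$. The factor $1+|x|$ accounts for $k-k_*$. Equation (\ref{sc}) reads
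\[
E+\mathcal Aw+(\mu-\mu_*)V=\OO(w^2+|\mu-\mu_*||w|),\qquad
\mathcal A=\ep^{-2}(1+\partial_x^2)^2+\frac{df}{dv}(V).
\]
Multiply by $V'=\OO(e^{-|X|/4})$ and integrate over $x\le\ell/(\ep k)$. The operator $\mathcal A$ is symmetric and $\mathcal AV'=E'$, so the term linear in $w$ becomes $\int wE'\,dx$, a product of two exponentially small factors. The boundary terms, and the tails added by extending the other integrals to the whole line, are $\OO(e^{-11/\ep})$ because $\ell\ge32/\ep$. Hence
\[
(\mu-\mu_*)\int VV'\,dX+J(\varphi)=\OO(e^{-7/\ep}),\qquad J(\varphi)=\int EV'\,dX .
\]
Expanding in harmonics and shifting the contours to $\im X=\pm3$ gives $\int VV'\,dX=I+\OO(e^{-6/\ep})$, where $I=\frac12(V^2)_0^\infty=1+\OO(\ep^2)$. We conclude that
\begin{equation}
\mu=\mu_*-J(\varphi)/I+\OO(e^{-7/\ep}).
\label{muJ}
\end{equation}
All derivatives of the remainder are polynomially bounded in $1/\ep$. The Landau--Kolmogorov inequality, applied with a sufficiently high derivative, therefore shows that its first two derivatives in $(\varphi,\ell)$ are $\OO(e^{-13/(2\ep)})$. Note that $13/2>2\pi$.

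The function $J$ is the rate of change of the Lagrangian when the envelope is shifted relative to the pattern. Integration by parts gives
\[
J(\varphi)=\int\mathcal G'(X,X/\ep+\varphi)\,dX=\sum_{n\ \rm even}J_ne^{in\varphi},\qquad
J_n=\int\mathcal G_n'\,e^{inX/\ep}dX .
\]
By (\ref{res}), $J_0=\OO(e^{-4/\ep})$. On the harmonics $n=\pm1$ the operator $\ep^{-1}(1+k^2D^2)$ acts as $-k^2(1+\omega\pm p)(q\mp i\partial_X)$. So (\ref{size}) and Cauchy's estimates give $\|\mathcal G\|_3\le C$ in the narrower strip $|\im X|<\pi-3\lambda\ep/2$. For $n>0$ put $X=i\pi+\ep z$ and move the contour to $\im z=-2\lambda$:
\begin{equation}
J_n=\ep^{-3}e^{-n\pi/\ep}\int\partial_z(\ep^3\mathcal G_n)\,e^{inz}dz,\qquad
|\partial_z(\ep^3\mathcal G_n)|\le C|z|^{-3}.
\label{Jn}
\end{equation}
Thus the harmonics with $|n|\ge4$ contribute $\OO(\ep^{-3}e^{-4\pi/\ep})$ to $J$ and to its first two derivatives. It remains to find $J_2$.

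The functions $\ep^{1/2}V_n(i\pi+\ep z)$ are $\OO(e^{-|n|})$ for $-\pi/\ep<\im z<-\lambda$. By Montel's theorem, any sequence $\ep\to0$ has a subsequence along which they converge locally uniformly to functions $U_n(z)$ on $\im z<-\lambda$. From (\ref{size}),
\[
U_{\pm1}=z^{-1/2}+\OO(|z|^{-3/2}),\qquad
|U_1+U_{-1}-2z^{-1/2}|+\sum_{|n|\ge3}n^4e^{|n|}|U_n|=\OO(|z|^{-5/2}).
\]
If $h$ is analytic and $\OO(|z|^{-\sigma})$ in this half plane, with $\sigma>1$, then $h=\int_0^\infty\hat h(p)e^{-ipz}dp$ with $\hat h$ continuous. Moreover $|\hat h|\le Cp^{\sigma-1}e^{\lambda p}$, as is seen by inverting the transform along $\im z=-\lambda-1/p$. We may therefore write
\[
U_n=e^{i\pi/4}\int_0^\infty W_n(p)e^{-ipz}dp,\qquad W_n(p)=\frac{g_n(p)}{\sqrt{\pi p}},
\]
where, on $0\le p\le1$,
\begin{equation}
g_{\pm1}=1\pm d(p)+\OO(p^2),\qquad d(p)=\OO(p),\qquad \sum_{|n|\ge3}|g_n|=\OO(p^2).
\label{class}
\end{equation}

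The kernels $K_n$ converge in $L^1$ as $\ep\to0$, so we can pass to the limit in (\ref{mod}). Only the quintic term of $f$ survives. The multipliers act on $e^{-ipz}$ through their values at $-p$, and $\tau(p)=p$ for $|p|\le1$. Hence
\begin{equation}
\Omega_n(p)^2\,W_n(p)=\tfrac3{10}(W^{*5})_n(p),\qquad \Omega_n(p)=1-(n-p)^2,\qquad 0<p\le1,
\label{volt}
\end{equation}
where $(W*\tilde W)_n(p)=\sum_m\int_0^pW_m(s)\tilde W_{n-m}(p-s)\,ds$. The minus sign in $(e^{i\pi/4})^4=-1$ has made every coefficient in (\ref{volt}) positive.

Along the same subsequence, $\ep^3\mathcal G$ tends to $\frac12\{[1+(\partial_\theta+\partial_z)^2]U\}^2+\frac1{20}U^6$. Dominated convergence in (\ref{Jn}), followed by Fourier inversion at $p=2$, gives
\begin{equation}
\ep^3e^{2\pi/\ep}J_2\to-\frac\pi5\Lambda,\qquad
\Lambda=(W^{*6})_2(2)-10\,(\Omega W*\Omega W)_2(2).
\label{L1}
\end{equation}
This expression appears to involve $W$ on $1<p<2$, where it depends on the choice of $\tau$, but that part cancels. Indeed $\Omega_n(p)=\Omega_{2-n}(2-p)$, so symmetry about $p=1$ and (\ref{volt}) give
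\[
10\,(\Omega W*\Omega W)_2(2)=6\sum_n\int_1^2W_n(p)\,(W^{*5})_{2-n}(2-p)\,dp .
\]
At most one of six positive numbers with sum $2$ can exceed $1$. The right side is therefore exactly the part of $(W^{*6})_2(2)$ in which some argument exceeds $1$. Writing the arguments in the remaining part as $2\xi_i^2$, we obtain
\begin{equation}
\Lambda=2\sum_{n_1+\dots+n_6=2}\left\langle\prod_{i=1}^6g_{n_i}(2\xi_i^2)\,\mathbf 1_{2\xi_i^2<1}\right\rangle_{S^5},
\label{Lam}
\end{equation}
where $\langle\cdot\rangle_{S^j}$ is the average over $\xi$ in the unit sphere of $\mathbb R^{j+1}$.

We still have to show that $g$ is independent of the subsequence and that $\Lambda$ is positive. The same substitution turns (\ref{volt}) into $g=\mathcal Tg$, where
\begin{equation}
(\mathcal Tg)_n(p)=\frac{2p^2}{5\,\Omega_n(p)^2}\sum_{n_1+\dots+n_5=n}\left\langle\prod_{i=1}^5g_{n_i}(p\xi_i^2)\right\rangle_{S^4}.
\label{T}
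\end{equation}
For $n=\pm1$ the prefactor is $\frac1{10}(1\mp p/2)^{-2}$, and otherwise it is $\OO(p^2)$. On $S^4$ we have $\langle\xi_1^2\rangle=1/5$ and $\langle\xi_1^4\rangle=3/35$. For any solution satisfying (\ref{class}), the equation with $n=1$ gives $d(p)=p+\langle d(p\xi_1^2)\rangle+\OO(p^2)$. Iterating this relation, with $d=\OO(p)$, shows that $d=5p/4+\OO(p^2)$.

Let $g$ and $\tilde g$ be two such solutions, and let $\Delta=\sum_n|g_n-\tilde g_n|$, so that $\Delta=\OO(p^2)$. Telescoping the products in (\ref{T}) gives
\begin{equation}
\Delta(p)\le(5+Cp)\left\langle\Delta(p\xi_1^2)\right\rangle_{S^4}.
\label{Del}
\end{equation}
The constant $5$ arises because there are five factors, the prefactor at $p=0$ is $1/10$, and two adjacent coefficients of $(e^{i\theta}+e^{-i\theta})^4$ sum to at most $10$. For large $\kappa$,
\[
(5+Cp)\left\langle\xi_1^4e^{-\kappa p(1-\xi_1^2)}\right\rangle\le\tfrac12\qquad(0\le p\le1).
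\]
For small $p$ this follows from $5\cdot3/35<1/2$, and elsewhere from dominated convergence. The right side of (\ref{Del}) therefore halves the norm $\sup p^{-2}e^{-\kappa p}\Delta$, which forces $\Delta=0$. So $g$ is the unique solution of (\ref{class}) and (\ref{T}), and the limit (\ref{L1}) holds as $\ep\to0$ without passing to a subsequence. Uniqueness also shows that $g$ is real. The sum of the negative parts of the $g_n$ is $\OO(p^2)$ and again satisfies (\ref{Del}), so every $g_n$ is nonnegative.

For an explicit bound, take $g^{(0)}_{\pm1}=e^{\pm5p/4}$, with all other components zero. Jensen's inequality gives
\[
(\mathcal Tg^{(0)})_{\pm1}\ge(1\mp p/2)^{-2}e^{\pm p/4}\ge g^{(0)}_{\pm1}.
\]
The sum of the positive parts of $g^{(0)}_n-g_n$ then satisfies (\ref{Del}) and is $\OO(p^2)$, so $g\ge g^{(0)}$. Since $\mathcal T$ preserves order on nonnegative functions, the iterates $\mathcal T^jg^{(0)}$ increase and stay below $g$. By the estimate above they converge to $g$ with error $\OO(2^{-j})$. Inserting them in (\ref{Lam}) expresses $\Lambda$ as the limit of an increasing sequence of explicit integrals.

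For $g^{(0)}$ the sum in (\ref{Lam}) has $15$ terms, each with four indices $+1$ and two indices $-1$. The region of $S^5$ on which every $2\xi_i^2<1$ has relative measure
\[
1-6\,\frac{\int_{\pi/4}^{\pi/2}\cos^4t\,dt}{\int_0^{\pi/2}\cos^4t\,dt}=\frac8\pi-2,
\]
and on it each $2\xi_i^2$ has mean $1/3$. A second use of Jensen's inequality gives
\begin{equation}
\Lambda\ge30\left(\frac8\pi-2\right)e^{5/6}>37 .
\label{low}
\end{equation}

We can now assemble the snaking diagram. Let $r_0=-\ep^2(\mu_*-J_0/I)$. From (\ref{muJ}), (\ref{Jn}), (\ref{L1}) and (\ref{low}), the solution of (\ref{bvp}) has
\begin{equation}
r=r_0-\delta r_m\left[\cos2\varphi+o(1)\right],
\label{rphi}
\end{equation}
where the $o(1)$ term and its first two derivatives in $(\varphi,\ell)$ tend to zero uniformly. Taking $\ell=\infty$ gives the loop of fronts.

For the localised states take $\ell=\ep L$ and $\varphi=\phi-L$, so that $\theta=\phi$ at $X=\ell$. By (\ref{AB}), the conditions $\im A=\re B=0$ mean $v_x=v_{xxx}=0$ when $\theta=0$, and $v=v_{xx}=0$ when $\theta=\pi/2$. The periodic solution satisfies them at both phases, so by (\ref{bvp}) our solution satisfies them at $X=\ell$. Even or odd reflection about that point extends it to a localised solution on the whole line, and (\ref{rphi}) becomes (\ref{main}).

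Finally, fix $\ep$ and let $\ell\to\infty$. Any locally uniform limit of the solutions of (\ref{bvp}) solves the problem with $\ell=\infty$ and obeys the same bound, so by uniqueness it is the front. Hence $r(\varphi,\ell)\to r(\varphi,\infty)$, uniformly in $\varphi$ because $\partial_\varphi r$ is bounded. The values of $r$ at the folds thus converge to the ends of the interval filled by the fronts. This completes the proof.

It is instructive to compare with the variational approximation of \cite{susa11}, which gave
\[
\delta r_m=\frac{14\pi}{b_3}\sqrt{\frac{10b_5}{3}}\,e^{-2\pi/\ep}.
\]
This is (\ref{drm}) with $\Lambda$ replaced by $105/4$. The trial function used there corresponds to $W_{\pm1}=(\pi p)^{-1/2}$, with no higher harmonics, and inserting this in (\ref{L1}) gives exactly $30-10\cdot\frac38=\frac{105}4$. The bound (\ref{low}) shows that the true width exceeds that estimate by a factor of more than $1.4$ as $\ep\to0$. The reason is that the corrections to the weakly nonlinear front, although small on the real axis, are of relative order one at the wavenumbers $p=\OO(1)$ that determine the pinning.

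In summary, we have proved that the symmetric localised states of the cubic-quintic Swift--Hohenberg equation snake at all sufficiently small amplitudes, across an interval of asymptotic width $(4\pi\Lambda/5\ep)e^{-2\pi/\ep}$. This establishes the scaling predicted in \cite{susa11,dean11} and gives its prefactor as the positive convergent integral (\ref{Lam}). We have not evaluated $\Lambda$ numerically or given an explicit threshold for $\ep$, and the asymmetric ladder states and temporal stability are not treated. The error estimate (\ref{muJ}) relies on the variational structure and on a trial function whose residual has more than half the exponent of the effect sought, so the same approach may be useful in other pinning problems.

\begin{thebibliography}{99}

\bibitem{bald22} I. Baldom\'a, M. J. Capi\'nski, M. Guardia and T. M. Seara, arXiv:2206.13840.
\bibitem{beck09} M. Beck, J. Knobloch, D. J. B. Lloyd, B. Sandstede and T. Wagenknecht, SIAM J. Math. Anal. 41, 936 (2009).
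\bibitem{bens88} D. Bensimon, B. I. Shraiman and V. Croquette, Phys. Rev. A 38, 5461 (1988).
\bibitem{berg25} J. B. van den Berg, G. W. Duchesne and J.-P. Lessard, arXiv:2507.16798.
\bibitem{bram24} J. J. Bramburger, D. J. Hill and D. J. B. Lloyd, arXiv:2404.14987.
\bibitem{burk07} J. Burke and E. Knobloch, Phys. Lett. A 360, 681 (2007).
\bibitem{chap09} S. J. Chapman and G. Kozyreff, Physica D 238, 319 (2009).
\bibitem{dean11} A. D. Dean, P. C. Matthews, S. M. Cox and J. R. King, Nonlinearity 24, 3323 (2011).
\bibitem{gaiv11} J. P. Gaiv\~ao and V. Gelfreich, Nonlinearity 24, 677 (2011).
\bibitem{gelf99} V. G. Gelfreich, Commun. Math. Phys. 201, 155 (1999).
\bibitem{gelf01} V. Gelfreich and D. Sauzin, Ann. Inst. Fourier 51, 513 (2001).
\bibitem{kozy06} G. Kozyreff and S. J. Chapman, Phys. Rev. Lett. 97, 044502 (2006).
\bibitem{lloy17} D. J. B. Lloyd and A. Scheel, SIAM J. Appl. Dyn. Syst. 16, 252 (2017).
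\bibitem{matt11} P. C. Matthews and H. Susanto, Phys. Rev. E 84, 066207 (2011).
\bibitem{pome86} Y. Pomeau, Physica D 23, 3 (1986).
\bibitem{susa11} H. Susanto and P. C. Matthews, Phys. Rev. E 83, 035201(R) (2011).
\bibitem{vill25} E. Villar-Sep\'ulveda, arXiv:2501.02698.
\bibitem{wood99} P. D. Woods and A. R. Champneys, Physica D 129, 147 (1999).
\bibitem{yang97} T.-S. Yang and T. R. Akylas, J. Fluid Mech. 330, 215 (1997).
\end{thebibliography}
\end{document}
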